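\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bu}{\mathbf{u}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{assump}{Assumption}[section]
\numberwithin{equation}{section}

\begin{document}

\title{On the non-uniqueness of entropy solutions to Cahn--Hilliard and thin-film equations with degenerate mobilities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Cahn--Hilliard equation with a mobility that vanishes to order $n$ at a pure phase, and the thin-film equation with mobility $h^n$. For $\frac12<n<\frac34(3-\sqrt3)\approx0.951$ and every smooth potential, we construct an initial datum with infinitely many solutions, already in one space dimension. All of them satisfy the energy inequality and the entropy estimates that enforce a zero contact angle, and all are limits of positive classical solutions of the usual regularization. The datum is of class $C^3$ and touches the pure phase at one point. For $n=\frac34$ it is of class $C^\infty$. The exponent $n=1$ is not covered.
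\end{abstract}

\section{Introduction}
Many diffuse interface models for phase separation and tumour growth are built on the Cahn--Hilliard equation
\begin{align}\label{CH}
\varphi_t=\mathrm{div}\,(m(\varphi)\nabla\mu),\qquad \mu=\Psi'(\varphi)-\Delta\varphi ,
\end{align}
with no-flux boundary conditions. Here $\varphi$ is the order parameter, $\mu$ is the chemical potential and $\Psi$ is a double-well potential. The mobility $m$ is called degenerate if it vanishes in a pure phase, as do $(1-\varphi^2)^n$ and $(1+\varphi)_+^n$. In terms of $h=1+\varphi$, the leading part of \eqref{CH} near $\varphi=-1$ is the thin-film equation, which in one dimension reads
\begin{align}\label{TF}
h_t+(h^nh_{xxx})_x=0.
\end{align}

Existence of weak solutions goes back to Bernis and Friedman \cite{BF} for \eqref{TF} and to Elliott and Garcke \cite{EG} for \eqref{CH}; see \cite{CGR,GLNS} for recent extensions. Weak solutions of \eqref{TF} are not unique if the contact angle is left free \cite{BBD}, see also \cite{KB}. Beretta, Bertsch and Dal Passo \cite{BBD} and Bertozzi and Pugh \cite{BP} constructed, for $0<n<3$, solutions obeying a family of entropy estimates which force this angle to vanish. These are known as strong or entropy solutions, and their uniqueness has been a basic open question since then. It is known for positive data when $n\ge4$ \cite{BF}, and in classes of solutions close to special profiles, see for example \cite{GKO,John}. Uniqueness is also the subject of the recent preprint \cite{TC}. For a non-local tumour model with degenerate mobility, Frigeri, Lam and Rocca \cite{FLR} proved continuous dependence on the data, and they point out that uniqueness is open for the local equation \eqref{CH}.

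We show that the answer is negative for the exponents
\begin{align}\label{range}
\frac12<n<n_*:=\frac34(3-\sqrt3)=0.9509\ldots
\end{align}
Our first result, Theorem \ref{thm:ss}, gives infinitely many self-similar solutions of \eqref{TF} with zero contact angle and initial datum $x_+^{3/n}$. Our second result, Theorem \ref{thm:main}, gives infinitely many entropy solutions of \eqref{CH} with the same datum on a bounded interval. It applies to $m(\varphi)=(1-\varphi^2)^n$ with any smooth potential, and to \eqref{TF} itself. To our knowledge these are the first examples of non-uniqueness of entropy solutions to \eqref{TF}. We stress that the mobilities in question are not Lipschitz at the pure phase. The case $n\ge1$ considered in \cite{EG}, including $m(\varphi)=1-\varphi^2$, remains open.

The mechanism is the following. Equation \eqref{TF} has the receding wave $(x-ct)_+^{3/n}$, and also receding waves with a quadratic front. For $n<n_*$ the latter approach the former in an oscillatory way away from the front. If the quadratic region is given a width $\eps t$, this oscillation excites a mode that grows at spatial infinity, with an amplitude that changes sign infinitely often as $\eps\to0$. Each zero of the amplitude yields a solution.

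Travelling waves of \eqref{TF} were classified by phase plane methods in \cite{BKO}, and power-law data were studied formally and numerically in \cite{BKL}. Obtaining multiplicity from a spiral around a singular solution is an idea from second order equations \cite{JL,SW,GGM}. Passing from self-similar to finite energy non-uniqueness follows the programme of \cite{JS}. For this step we use a relative energy in the spirit of \cite{GLT}, with an extra term for the region where $h$ should vanish.

Section \ref{sec:main} contains the assumptions and results. The self-similar solutions are constructed in Section \ref{sec:ss}. In Section \ref{sec:approx} they are turned into approximate solutions of \eqref{CH} of arbitrarily high order, and in Section \ref{sec:exact} we find entropy solutions close to these.

\paragraph{Notation.} We set $\Omega=(0,1)$ and $\Omega_T=\Omega\times(0,T)$, and write $(\cdot,\cdot)$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\Omega)$. Throughout,
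\[
a:=3/n,\qquad \kappa:=(a-1)(a-2),\qquad c:=a\kappa ,
\]
so that \eqref{range} means $2+2/\sqrt3<a<6$. The symbol $D$ denotes the derivative $y\partial_y$ in a positive variable. It is unchanged when that variable is rescaled. For $\lambda>0$ we put $(D+\lambda)^{-1}g=y^{-\lambda}\int_0^ys^{\lambda-1}g(s)\,ds$. The letters $C$ and $\nu$ stand for large and small positive constants. A matrix is hyperbolic if it has no eigenvalue on the imaginary axis.

\paragraph{Useful preliminaries.} We use the following classical facts.
\begin{itemize}
\item[(P1)] \emph{Regular singular points} \cite[Ch.~4]{CL}. If $A(z)$ is an entire matrix function and no two eigenvalues of $A(0)$ differ by a non-zero integer, then $z\bu'=A(z)\bu$ has a fundamental matrix $\Pi(z)z^{A(0)}$ with $\Pi$ entire and $\Pi(0)=I$.
\item[(P2)] \emph{Stable manifolds} \cite{CL,Coppel}. Consider $\bu'=B(\zeta)\bu+\mathcal N(\zeta,\bu)$ for $\zeta\ge\zeta_1$. Suppose that $B$ is continuous and converges to a hyperbolic matrix with exactly one eigenvalue of positive real part, and that $\mathcal N=O(|\bu|^2)$ has uniformly bounded second $\bu$-derivatives near $0$. Then there is a $C^1$ function $\Theta$ near $0$, with $\Theta(0)=0$ and $\nabla\Theta(0)\neq0$, such that $\Theta(\bu(\zeta_1))=0$ implies $|\bu(\zeta)|\le C|\bu(\zeta_1)|e^{-\nu\zeta}$ for all $\zeta\ge\zeta_1$. Solutions of $\bu'=B\bu$ starting in the kernel of $\nabla\Theta(0)$ decay exponentially.
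\item[(P3)] \emph{Fredholm property} \cite{Palmer}. If $B$ is continuous on $\R$ and has hyperbolic limits at $\pm\infty$ with equally many eigenvalues of positive real part, then $\frac d{d\zeta}-B:C_b^1(\R)\to C_b(\R)$ is Fredholm of index zero. An entire family of such operators that is invertible at one point has a meromorphic inverse, by the analytic Fredholm theorem.
\item[(P4)] \emph{Phragm\'en--Lindel\"of principle.} An entire function of order less than $\frac12$ that is bounded on a ray is constant.
\end{itemize}

\section{Assumptions and main results}\label{sec:main}

\subsection{The thin-film equation on the line}
\begin{thm}[Self-similar solutions]\label{thm:ss}
Let $n$ satisfy \eqref{range}. There are pairwise distinct functions $F_k\in C^1(\R)$, $k\in\mathbb N$, and numbers $\xi_k,A_k>0$ with the following properties. The function $F_k$ vanishes on $(-\infty,\xi_k]$, it is smooth and strictly increasing on $(\xi_k,\infty)$, and
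\begin{alignat*}{2}
F_k(\xi)&=A_k(\xi-\xi_k)^2+O((\xi-\xi_k)^3)&\quad&\text{as }\xi\downarrow\xi_k,\\
F_k(\xi)&=(\xi-c)^a+O(e^{-\nu\xi^{1/3}})&&\text{as }\xi\to\infty .
\end{alignat*}
The function $h=t^aF_k(x/t)$ solves \eqref{TF} for $x>\xi_kt$, its flux $h^nh_{xxx}$ vanishes at $x=\xi_kt$, and $h(x,t)\to x_+^a$ locally uniformly as $t\to0$.
\end{thm}

\subsection{The Cahn--Hilliard equation on an interval}
Our solutions take values in $-1\le\varphi\le0$, so only this range enters the assumptions. From now on $m$ and $\Psi$ are regarded as functions of $h=1+\varphi\in[0,1]$.

\begin{assump}\label{ass}\
\begin{itemize}
\item[$\mathrm{(A1)}$] The exponent $n$ satisfies \eqref{range}.
\item[$\mathrm{(A2)}$] $m(s)=s^nb(s)$, where $b\in C^\infty([0,1])$ is positive and $b(0)=1$.
\item[$\mathrm{(A3)}$] $\Psi\in C^\infty([0,1])$. We write $f:=\Psi''$.
\end{itemize}
\end{assump}
The condition $b(0)=1$ only fixes the unit of time. Equation \eqref{CH} on $\Omega$ becomes
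\begin{align}\label{eq}
h_t+J[h]_x=0,\qquad J[h]:=m(h)\,(h_{xxx}-f(h)h_x),\qquad h_x=J[h]=0\text{ on }\partial\Omega ,
\end{align}
and its energy is $E(h)=\int_\Omega\frac12h_x^2+\Psi(h)\,dx$.

\begin{defn}\label{def}
An entropy solution of \eqref{eq} on $[0,T]$ with datum $h_0$ is a function
\[
h\in C(\overline{\Omega_T})\cap L^\infty(0,T;H^1)\cap L^2(0,T;H^2)\cap H^1(0,T;(H^1)'),\qquad 0\le h\le1,
\]
with $h(0)=h_0$ and $h_x=0$ on $\partial\Omega$ for a.e.\ $t$, which is smooth on $P:=\{h>0,\ t>0\}$ and has the following properties. With $J:=J[h]$ on $P$ and $J:=0$ elsewhere,
\begin{alignat}{2}
\langle h_t,\zeta\rangle&=(J,\zeta_x)&\quad&\text{for all }\zeta\in H^1\text{ and a.e. }t,\label{weak}\\
E(h(t))+\iint_{P\cap\Omega_t}\frac{J^2}{m(h)}&\le E(h_0)&&\text{for all }t\in(0,T],\label{energy}
\end{alignat}
and
\begin{align}\label{entropy}
h^{\beta/2}\in L^2(0,T;H^2),\qquad h^{\beta/4}\in L^4(0,T;W^{1,4})\qquad\text{for all }\beta\in(\tfrac32,3).
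\end{align}
\end{defn}

Condition \eqref{entropy} is the full family of entropy estimates of \cite{BBD,BP}. The usual way to obtain such solutions is to replace $m$ by
\begin{align}\label{mdelta}
m_\delta(s):=\big(m(s)^{-1}+\delta s^{-4}\big)^{-1},\qquad\delta>0 .
\end{align}

\begin{thm}[Non-uniqueness]\label{thm:main}
Under Assumption \ref{ass} there are $T>0$ and $h_0\in C^3(\overline\Omega)$, with $h_0(0)=0$ and $0<h_0\le\frac12$ on $(0,1]$, for which \eqref{eq} has infinitely many entropy solutions $h_k$ on $[0,T]$. They satisfy
\begin{align}\label{blowup}
\lim_{t\to0}t^{-a}h_k(t\xi,t)=F_k(\xi)\qquad\text{for all }\xi\ge0,
\end{align}
so that no two of them agree on any interval $(0,T')$. Each $h_k$ is a uniform limit of positive classical solutions of \eqref{eq} with mobilities $m_\delta$, $\delta\to0$, whose initial data converge to $h_0$ in $H^1$. If $n=\frac34$, the even extension of $h_0$ belongs to $C^\infty([-1,1])$.
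\end{thm}

\begin{remark}\label{rem}
$\mathrm{(1)}$ Even reflection gives an example with an interior zero. Adding dummy variables gives examples on cylinders in every dimension.

$\mathrm{(2)}$ Entropy solutions satisfy the flux identity used in \cite{EG}. Indeed, $h^{n-1}h_x\in L^2$ by \eqref{entropy} with $\beta=2$. For a.e.\ $t$ and Lipschitz $\zeta$ vanishing on $\partial\Omega$ it follows that
\[
\int_{\{h>0\}}m(h)\zeta h_{xxx}\,dx=-\int_\Omega(m(h)\zeta)_xh_{xx}\,dx .
\]
To see this, insert a factor $\chi(h/\delta)$, where $\chi$ is smooth, $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. The extra term is at most $C\int_{\{\delta<h<2\delta\}}h^{n-1}|h_xh_{xx}|$, which tends to zero. The same argument works with $h$ in place of $m(h)$.

$\mathrm{(3)}$ The mobility $(1-\varphi^2)^n$ and a smooth potential satisfy the conditions $\mathrm{(C1)}$, $\mathrm{(C2)}$ and $\mathrm{(C4)}$ of \cite{FLR}. They do not satisfy the further conditions under which uniqueness is proved there for the non-local model.
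\end{remark}

\section{Self-similar solutions}\label{sec:ss}

\subsection{A change of variables}
Suppose that $h_x>0$ where $h>0$. Define $X$ and $q$ by
\[
h(X(y,t),t)=y^a,\qquad X_y=q^{-1/2}\qquad(y>0).
\]
Then $\partial_x=q^{1/2}y^{-1}D$. With $\cP:=(D+a-2)(D+2a-2)$ we find
\begin{align}\label{derivs}
h_x=ay^{a-1}q^{1/2},\qquad h_{xx}=\tfrac a2y^{a-2}(D+2a-2)q,\qquad h_{xxx}=\tfrac a2y^{a-3}q^{1/2}\cP q .
\end{align}
Write the flux as $J[h]=ahj$. Since $h_t=-h_xX_t$, the differential equation in \eqref{eq} is equivalent to $X_t=(D+a)j$. The definition of $j$, and the result of applying $D$ to this equation, give
\begin{align}\label{hodo}
\cP q=\frac{2j}{b(y^a)\,q^{1/2}}+2y^2f(y^a),\qquad D(D+a)j=y\,\partial_tq^{-1/2}.
\end{align}
For \eqref{TF} we have $b=1$ and $f=0$. The wave $(x-ct)_+^a$ corresponds to $(q,j)=(1,\kappa)$. The ansatz $(q,j)=(Q,V)(\eta)$ with $\eta=y/t$ leads to
\begin{align}\label{profile}
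\cP Q=2VQ^{-1/2},\qquad D(D+a)V=-\eta\,DQ^{-1/2}.
\end{align}
This system is invariant under
\begin{align}\label{scaling}
(Q,V)(\eta)\mapsto(\lambda^2Q,\lambda^3V)(\lambda^{-4}\eta),\qquad\lambda>0 .
\end{align}

\begin{prop}\label{prop:profile}
System \eqref{profile} has infinitely many solutions on $(0,\infty)$ with $Q>0$ and
\begin{alignat}{2}
&\log Q=(2-a)\log\eta+\mathrm{const}+O(\eta^{a/2}),\quad V=V(0)+O(\eta^{a/2})&\quad&\text{as }\eta\to0,\label{at0}\\
&\log Q=O(e^{-\nu\eta^{1/3}}),\quad V=\kappa+O(e^{-\nu\eta^{1/3}})&&\text{as }\eta\to\infty,\label{atinf}
\end{alignat}
where $V(0)>0$. The error terms keep their order under repeated application of $D$.
\end{prop}

For the proof we introduce variables that are invariant under \eqref{scaling}:
\[
p=\frac{DQ}Q,\qquad w=VQ^{-3/2}-\kappa,\qquad g=\frac{Q^{1/2}DV}\eta,\qquad z=\frac\eta{Q^2}.
\]
They satisfy
\begin{equation}\label{reduced}
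\begin{aligned}
Dp&=2w-(3a-4)p-p^2,&\qquad Dw&=zg-\tfrac32(\kappa+w)p,\\
Dg&=\tfrac12p-(a+1)g+\tfrac12pg,& Dz&=(1-2p)z .
\end{aligned}
\end{equation}
As long as $|p|\le\frac14$ we can take $z$ as the independent variable. Then $\bu=(p,w,g)$ solves
\begin{align}\label{zsystem}
z\frac{d\bu}{dz}=A(z)\bu+\mathcal N(z,\bu),\qquad
A(z)=\begin{pmatrix}4-3a&2&0\\-\frac32\kappa&0&z\\ \frac12&0&-a-1\end{pmatrix},
\end{align}
with $\mathcal N=O(|\bu|^2)$ uniformly for $0\le z\le1$. The eigenvalues of $A(0)$ are $-a-1$ and the roots of $\beta^2+(3a-4)\beta+3\kappa$, namely
\[
\beta_\pm=-\sigma\pm i\omega,\qquad\sigma=\tfrac12(3a-4),\qquad\omega^2=\tfrac14(3a^2-12a+8).
\]
The two inequalities in \eqref{range} say exactly that
\begin{align}\label{gap}
\sigma<a+1\qquad\text{and}\qquad\omega^2>0 .
\end{align}
Let $\mathbf e_+$ be an eigenvector for $\beta_+$. Its first component is non-zero. Let $\Pi$ be given by (P1).

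\subsection{Solutions starting at the front}
For $\eps\in(0,1]$ put $\eta=\eps\xi$, $Q=\xi^{2-a}e^u$ and $V=\kappa+\eps W$. Then \eqref{profile} becomes
\begin{align*}
D(D+a)u&=2(\kappa+\eps W)\,\xi^{3(a-2)/2}e^{-3u/2}-(Du)^2,\\
D(D+a)W&=\tfrac12\xi^{a/2}e^{-u/2}(Du+2-a).
\end{align*}
This system also makes sense for $\eps=0$. Note that $3(a-2)/2>a/2$. We invert $D(D+a)$ by integrating from $0$, and use the norm $\sup_{0<\xi\le\xi_0}\xi^{-a/2}(|u|+|Du|+|W|+|DW|)$. On a fixed large ball the resulting map has Lipschitz constant $O(\xi_0^{a/2})$, so it is a contraction for small $\xi_0$. We obtain a solution that depends continuously on $\eps\in[0,1]$. It satisfies \eqref{at0} with $V(0)=\kappa$, and the bounds on higher derivatives follow by differentiating the equations. Moreover $g=Q^{1/2}DW/\xi$ and $z=\eps\xi Q^{-2}$, so $\bu$ and $z$ extend continuously to $\eps=0$, where $z\equiv0$.

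\paragraph{The case $\eps=0$.} Here $V=\kappa$, and $Q$ solves the damped oscillator equation
\begin{align}\label{osc}
D^2Q+(3a-4)DQ+U'(Q)=0,\qquad U(Q)=\kappa Q^2-4\kappa Q^{1/2}.
\end{align}
Since $\cP Q>0$, the function $\xi^{a-2}(D+2a-2)Q$ increases from its initial value $a$. Hence $\xi^{2a-2}Q$ increases, and $Q$ cannot reach zero. The quantity $\frac12(DQ)^2+U(Q)$ decreases. Therefore the solution is global, $Q$ and $DQ$ are bounded for $\xi\ge1$, and $\int_1^\infty(DQ)^2\,d\xi/\xi<\infty$. By \eqref{osc}, $D^2Q$ is bounded below, and so $DQ\to0$. Then $U(Q)$ converges, and hence so does $Q$. If the limit were not $1$, then $D^2Q$ would have a non-zero, possibly infinite, limit, which is impossible. Thus $Q\to1$ and $(p,w)\to0$.

For $z=0$ the first two equations in \eqref{reduced} form a closed system with a focus at the origin, and our solution is not the zero solution. In a norm adapted to the focus, $D\log|(p,w)|\to-\sigma$. The third equation and $\sigma<a+1$ then give
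\begin{align}\label{rates}
|(p,w)|=\xi^{-\sigma+o(1)},\qquad|g|\le\xi^{-\sigma+o(1)}\qquad\text{as }\xi\to\infty .
\end{align}

\subsection{Solutions decaying at infinity}
For $z\ge1$ we use the variable $\zeta=3z^{1/3}$ and the unknown $(p,z^{-1/3}w,z^{1/3}g)$. System \eqref{zsystem} then has the form required in (P2), with limit matrix
\[
\begin{pmatrix}0&2&0\\0&0&1\\ \frac12&0&0\end{pmatrix},
\]
whose eigenvalues are the cube roots of unity. We obtain a function $\Theta$ such that $\Theta(\bu|_{z=1})=0$ implies that the solution exists for all $z\ge1$, has $|p|\le\frac14$, and decays like $e^{-\nu z^{1/3}}$. We claim that
\begin{align}\label{transv}
\vartheta:=\nabla\Theta(0)\cdot\Pi(1)\mathbf e_+\ne0 .
\end{align}
Otherwise the real and imaginary parts of the solution $z^{\beta_+}\Pi(z)\mathbf e_+$ of the linearized system would decay as in (P2). Its first component has the form $z^{\beta_+}\sum_{k\ge0}c_kz^k$ with $c_0\ne0$. Eliminating $w$ and $g$ shows that this component solves
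\[
\pi(z\partial_z)p=zp,\qquad\pi(\beta):=(\beta+a)(\beta-\beta_+)(\beta-\beta_-).
\]
Hence $\pi(\beta_++k)c_k=c_{k-1}$, so $\sum c_kz^k$ is a non-constant entire function of order $\frac13$. It would be bounded on the positive axis, which contradicts (P4).

\subsection{Matching}
\begin{proof}[Proof of Proposition \ref{prop:profile}]
Let $\xi_1$ be large, and let $\bu^0$ be the value of $\bu$ at $\xi_1$ for $\eps=0$. Let $\alpha$ be the coefficient of $\mathbf e_+$ when $\bu^0$ is expanded in eigenvectors of $A(0)$. The real eigenvector is $(0,0,1)$, so $|\alpha|$ is comparable to $|(p,w)(\xi_1)|$. By \eqref{rates},
\begin{align}\label{small}
|\bu^0|\to0\quad\text{and}\quad|\bu^0|^2/|\alpha|\to0\qquad\text{as }\xi_1\to\infty .
\end{align}
For fixed $\xi_1$ and small $\eps>0$ the solution exists up to $\xi_1$. There $z$ takes a value $z_\eps>0$, which is continuous in $\eps$, and we have $z_\eps\to0$ and $\bu\to\bu^0$ as $\eps\to0$.

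Set $\mathbf y=\Pi(z)^{-1}\bu$ and $s=\log(z/z_\eps)$. For $z_\eps\le z\le1$, system \eqref{zsystem} reads
\[
d\mathbf y/ds=A(0)\mathbf y+O(|\mathbf y|^2),
\]
and $|e^{sA(0)}|\le Ce^{-\sigma s}$ by \eqref{gap}. If $|\bu^0|$ is small, Duhamel's formula and a continuity argument show that the solution reaches $z=1$, and that
\[
|\mathbf y(s)|\le C|\bu^0|e^{-\sigma s},\qquad|\mathbf y(s)-e^{sA(0)}\mathbf y(0)|\le C|\bu^0|^2e^{-\sigma s}.
\]
Here $C$ is independent of $\xi_1$ and $\eps$. The point $z=1$ corresponds to $s_\eps=-\log z_\eps\to\infty$. Since $a+1>\sigma$, the real eigenvalue does not contribute to leading order. Thus, as $\eps\to0$,
\[
e^{\sigma s_\eps}\,\Theta(\bu|_{z=1})=2\,\mathrm{Re}\big(\vartheta\alpha e^{i\omega s_\eps}\big)+O(|\bu^0|^2)+o(1).
\]
By \eqref{transv} and \eqref{small} we can fix $\xi_1$ so that the $O$-term is at most $|\vartheta\alpha|$. The left-hand side is continuous in $\eps$ and changes sign infinitely often. It therefore vanishes along a sequence $\eps_k\downarrow0$.

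For these values, $\bu$ decays like $e^{-\nu z^{1/3}}$ and $D\log z\in[\frac12,\frac32]$ for $z\ge1$. So the solution exists for all $\eta$, the function $\log Q$ converges, and $z$ is comparable to $\eta$ at infinity. We apply \eqref{scaling} to make the limit of $Q$ equal to $1$. This gives \eqref{atinf}, and the derivatives are estimated from \eqref{reduced}. Before rescaling, the solutions had the same value $V(0)=\kappa$ and different coefficients $\eps_k^{a-2}$ of $\eta^{2-a}$ in $Q$. They lie on different orbits of \eqref{scaling}, and so they remain distinct.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ss}]
Given $(Q,V)$, define
\begin{align}\label{Z}
Z(\eta):=c+\eta+\int_\eta^\infty(1-Q^{-1/2})\,d\eta',\qquad F(Z(\eta)):=\eta^a,
\end{align}
and $F:=0$ on $(-\infty,Z(0)]$. For $X=tZ(y/t)$ we have $X_y=Q^{-1/2}$ and $X_t=Z-DZ$. By \eqref{profile}, $Z-DZ-(D+a)V$ is constant, and by \eqref{atinf} the constant is zero. So $t^aF(x/t)$ solves \eqref{TF} with flux $ahV$, and $Z(0)=aV(0)>0$. The expansions of $F$ follow from \eqref{at0} and \eqref{atinf}, and the second one gives the initial datum. Since $F$ determines $Q$ and $V$, distinct pairs give distinct profiles.
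\end{proof}

\section{Approximate solutions}\label{sec:approx}
Put $G(s):=s/m(s)$, with $G(0)=0$. This section proves the following statement. It is essential that $C_*$ does not depend on $N$.

\begin{prop}\label{prop:approx}
There is a datum $h_0$ with the properties listed in Theorem \ref{thm:main} such that the following holds for each profile $F=F_k$. There is $C_*$, and for each integer $N\ge1$ there are $T_N$, $C_N$ and functions $S(t)$, $\bar h(x,t)$, $\bar v(x,t)$ on $0<t\le T_N$, such that, with $d:=x-S(t)$:
\begin{itemize}
\item[$\mathrm{(R1)}$] $S\in C^1$ and $t/C_*\le S\le\frac12$. We have $\bar h(t)\in H^2$, $\bar h=0$ for $d\le0$, and $\bar h_x(1,t)=0$. For $d>0$ we have $\bar h_{xx}=\Lambda$, where $\Lambda$ is locally Lipschitz on $\overline\Omega\times(0,T_N]$ and equals a function $\Lambda_0(t)$ for $d\le0$.
\item[$\mathrm{(R2)}$] $\Lambda_0\ge t^{a-2}/C_*$, $|\Lambda_0'|\le C_*\Lambda_0/t$, $|\bar h_x|\le C_*$, and $d_+^2(t+d_+)^{a-2}/C_*\le\bar h\le\frac34$.
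\item[$\mathrm{(R3)}$] $\bar h_t+(\bar h\bar v)_x=0$, where $\bar v(t)\in W^{2,\infty}$, $\bar v=0$ on $\partial\Omega$, $\bar v(S,t)=S'$, and $|\partial_x^i\bar v|\le C_*(t+|d|)^{-i}$ for $i=0,1,2$.
\item[$\mathrm{(R4)}$] The residual $r:=\Lambda_x-f(\bar h)\bar h_x-\bar vG(\bar h)$ satisfies $|r|\le C_Nt^N$.
\item[$\mathrm{(R5)}$] As $t\to0$, $\bar h(t)\to h_0$ in $H^1$ and $t^{-a}\bar h(t\xi,t)\to F(\xi)$ for $\xi\ge0$.
\end{itemize}
\end{prop}

\subsection{The initial datum}
We first find a travelling wave of the full equation. Extend $b$ and $f$ smoothly to a neighbourhood of $0$. For small $\lambda=(\lambda_1,\lambda_2)$ consider
\[
\cP q=\frac{2\kappa}{b(\lambda_2y^a)\,q^{1/2}}+2\lambda_1y^2f(\lambda_2y^a),\qquad0<y\le1 .
\]
The linearization at $q=1$, $\lambda=0$ is $(D-\beta_+)(D-\beta_-)$. As $\mathrm{Re}\,\beta_\pm<0$, this operator has a bounded inverse on bounded continuous functions, given by integration from $0$. The implicit function theorem yields a unique solution $q(y;\lambda)$ near $1$, which is smooth in $\lambda$. By uniqueness, $q(y;\lambda)=q(1;\lambda_1y^2,\lambda_2y^a)$. Hence
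\[
q_*(y):=q(1;y^2,y^a),\qquad j=\kappa
\]
is a stationary solution of \eqref{hodo} on some interval $(0,y_0]$. The function $\ell_*:=\log q_*$ is a smooth function of $(y^2,y^a)$ that vanishes at the origin.

Let $X_*(y)=\int_0^yq_*^{-1/2}$ and $h_*(X_*(y))=y^a$. Then $h_*(x-ct)$ solves the differential equation in \eqref{eq}. We take $y_0$ so small that $x_0:=X_*(y_0)\le\frac12$ and $y_0^a\le\frac14$. We choose $h_0$ equal to $h_*$ on $[0,x_0]$, smooth on $(0,1]$ with $0<h_0\le\frac12$, and constant near $x=1$. By \eqref{derivs} and $a>3$ we have $h_0\in C^3(\overline\Omega)$. If $a=4$, then $X_*$ extends to a smooth odd function, so $h_0$ extends to a smooth even function.

\subsection{The linearized problem}
Fix $(Q,V)$ and put $L=\log Q$. We use the variables $\eta=y/t$ and $\tau=\log t$, in which $y\partial_t$ becomes $\eta(\partial_\tau-D)$. In terms of $\ell=\log q$, system \eqref{hodo} reads $R_1=R_2=0$, where
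\begin{align*}
R_1&:=D^2\ell+(D\ell+a-2)(D\ell+2a-2)-\frac{2je^{-3\ell/2}}{b(y^a)}-2y^2f(y^a)e^{-\ell},\\
R_2&:=D(D+a)j-\eta(\partial_\tau-D)e^{-\ell/2}.
\end{align*}
For $b=1$ and $f=0$, the linearization at $(L,V)$ is $\cL(\partial_\tau)$, with
\[
\cL(\gamma)\begin{pmatrix}u\\k\end{pmatrix}:=\begin{pmatrix}D^2u+(2DL+3a-4)Du+Q^{-3/2}(3Vu-2k)\\ D(D+a)k+\frac12\eta(\gamma-D)(Q^{-1/2}u)\end{pmatrix}.
\]
Let $\cS$ be the space of smooth $u$ on $(0,\infty)$ such that $D^iu=O(\eta^{a/2})$ at $0$ for all $i\ge1$, and $D^iu=O(e^{-\nu\eta^{1/3}})$ at infinity for all $i\ge0$ and some $\nu>0$. Let $\cS_0$ be the subspace on which also $u=O(\eta^{a/2})$ at $0$. We write $\cS[\tau]$ and $\cS_0[\tau]$ for polynomials in $\tau$ with coefficients in these spaces.

\begin{lem}\label{lem:linear}
For every $\gamma_0\in\R$, the operator $\cL(\gamma_0+\partial_\tau)$ maps $\cS[\tau]^2$ onto $\cS_0[\tau]^2$.
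\end{lem}

\begin{proof}
\emph{Fredholm property.} Put $\rho=(1+\eta)^{1/3}$ and $d\zeta=\rho\,d\eta/\eta$. Then $\zeta=\log\eta+O(1)$ at $0$ and $\zeta=3\eta^{1/3}+O(1)$ at infinity. We write $\cL(\gamma)$ as a first order system in $\zeta\in\R$ for
\[
\mathbf U=(u,\ \rho^{-1}Du,\ \rho^{-2}k,\ \rho^{-3}Dk).
\]
By \eqref{at0} and \eqref{atinf}, the coefficient matrix has limits that do not depend on $\gamma$. At $-\infty$ the limit system is $\mathbf U'=(U_2,-aU_2,U_4,-aU_4)$, with eigenvalues $0,0,-a,-a$. At $+\infty$ it is $\mathbf U'=(U_2,2U_3,U_4,\frac12U_2)$, with eigenvalues $0$ and the cube roots of unity. For $0<\nu<\frac12$, both limits of the system for $e^{\nu\zeta}\mathbf U$ are hyperbolic, with two eigenvalues of positive real part. By (P3), $\cL(\gamma)$ defines an entire family $\mathcal T(\gamma)$ of Fredholm operators of index zero on the spaces with weight $e^{\nu\zeta}$.

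\emph{Regularity.} Suppose that $e^{\nu\zeta}\mathbf U$ is bounded and $\cL(\gamma)(u,k)\in\cS_0^2$. Near $0$, the coefficients $DL+a-2$, $Q^{-3/2}$ and $\eta Q^{-1/2}$ are $O(\eta^{a/2})$. Hence $D(D+a)u$ and $D(D+a)k$ are $O(\eta^{a/2-\nu})$. The weight excludes the solution $\eta^{-a}$, so $Du$ and $Dk$ have the same order, and $u$, $k$ are bounded. Repeating the argument gives $Du,Dk=O(\eta^{a/2})$. Differentiating the equations at both ends, we obtain $u,k\in\cS$.

\emph{Injectivity for large real $\gamma$.} Let $(u,k)$ be a real element of the kernel. By \eqref{profile}, the first equation is equivalent to $\cP(Qu)=Q^{-1/2}(2k-Vu)$. The formal adjoint of $D(D+a)$ for the measure $\eta^{2a-3}d\eta$ is $\cP$. We multiply the second equation by $\eta^{2a-3}Qu$ and integrate by parts. The boundary terms vanish, and we obtain
\[
\int_0^\infty\Big[Q^{-1/2}(2k^2-Vuk)+\tfrac14\big(2\gamma+2a-1+\tfrac32DL\big)\,\eta Q^{1/2}u^2\Big]\eta^{2a-3}\,d\eta=0 .
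\]
The functions $V$ and $DL$ are bounded, and $Q^{-1}\le C\eta$ because $a>3$. For large $\gamma$, Young's inequality gives $u=k=0$.

\emph{Conclusion.} By (P3), $\mathcal T(\gamma)^{-1}$ is meromorphic. Consider a right-hand side $\tau^i\mathbf f$, where $\mathbf f$ comes from an element of $\cS_0^2$, and choose $\nu$ so small that $e^{\nu\zeta}\mathbf f$ is bounded. The real part of
\[
\operatorname*{Res}_{\gamma=\gamma_0}\ i!\,(\gamma-\gamma_0)^{-i-1}e^{(\gamma-\gamma_0)\tau}\,\mathcal T(\gamma)^{-1}\mathbf f
\]
is a solution that is polynomial in $\tau$. Since $\partial_\gamma\cL$ maps $\cS^2$ into $\cS_0^2$, the regularity step applies to its coefficients, one after the other from the highest degree down.
\end{proof}

\subsection{Expansion near the front}
Let $\chi$ be smooth, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Let $\gamma$ run over the numbers $2i+ai'\in(0,N+1]$ with integers $i,i'\ge0$. For $0<y\le y_0$ we set
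\begin{align}\label{ansatz}
\ell=L(\eta)+\chi(\eta)\ell_*(y)+\sum_\gamma t^\gamma u_\gamma,\qquad j=V(\eta)+\sum_\gamma t^\gamma k_\gamma,\qquad u_\gamma,k_\gamma\in\cS[\tau].
\end{align}
We insert this into $(R_1,R_2)$ and expand in powers of $t$ by Taylor's formula, using $y^2=t^2\eta^2$ and $y^a=t^a\eta^a$.

For $\eta\le1$, each of the terms displayed in $R_1$ and $R_2$ is $O(\eta^{a/2})$. For $\eta\ge2$ we subtract the residual of $(\ell_*,\kappa)$, which is zero. Every remaining term then contains one of the factors $L$, $V-\kappa$, $u_\gamma$, $k_\gamma$, or a derivative of these. Their decay absorbs the powers of $\eta$ produced by Taylor's formula. Consequently the coefficients of the expansion lie in $\cS_0[\tau]$, and the remainder obeys the same type of bound in $\eta$.

The coefficient of $t^0$ vanishes by \eqref{profile}. The coefficient of $t^\gamma$ is $\cL(\gamma+\partial_\tau)(u_\gamma,k_\gamma)$ plus terms determined by smaller exponents. By Lemma \ref{lem:linear} we can make these coefficients vanish in turn. For small $t$ we arrive at
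\begin{align}\label{residual}
|R_1|+|R_2|\le C_Nt^N\min(\eta^{a/2},\eta^{-1}).
\end{align}

Now define $q=e^\ell$ and
\[
X(y,t):=x_0+ct-\int_y^{y_0}q^{-1/2}\,dy',\qquad S(t):=X(0,t).
\]
Let $h^{\rm in}$ and $v^{\rm in}$ be given by
\[
h^{\rm in}(X(y,t),t)=y^a,\qquad v^{\rm in}=a(D+a)^{-1}X_t ,
\]
with $h^{\rm in}=0$ for $x\le S$. Then $h^{\rm in}v^{\rm in}=-\int_S^xh^{\rm in}_t$ and $v^{\rm in}(S,t)=S'$. Dominated convergence gives $X(t\eta,t)/t\to Z(\eta)$ locally uniformly on $[0,\infty)$, with $Z$ as in \eqref{Z}. This proves the second limit in (R5) and the bounds on $S$.

\paragraph{The residual.} The function $X_t-(D+a)j$ has $D$-derivative $-R_2$, and at $y=y_0$ it is smaller than any power of $t$. By \eqref{residual} it is $O(t^N)$, and hence $v^{\rm in}-aj=O(t^N)$. From \eqref{derivs},
\[
h^{\rm in}_{xxx}-f(h^{\rm in})h^{\rm in}_x-v^{\rm in}G(h^{\rm in})=\tfrac a2y^{a-3}q^{3/2}R_1-(v^{\rm in}-aj)G(h^{\rm in}).
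\]
For $\eta\le1$ we have $y^{a-3}q^{3/2}\le Ct^{a-3}\eta^{-a/2}$, and for $\eta\ge1$ this factor is bounded. So the right-hand side is $O(t^N)$, as required in (R4).

\paragraph{Bounds for $\eta\le1$.} Call a function of $(\eta,\tau)$ \emph{tame} if it and its $\tau$-derivatives are bounded, and all derivatives that contain at least one $D$ are $O(\eta^{a/2})$. Tameness is preserved by products, by composition with smooth functions, and by $(D+\lambda)^{-1}$ for $\lambda>0$. By \eqref{at0} and \eqref{ansatz}, $q=\eta^{2-a}e^{\tilde u}$ with $\tilde u$ tame. Therefore $d$ is comparable to $t\eta^{a/2}$, and
\[
\partial_x=t^{-1}e^{\tilde u/2}\eta^{-a/2}D .
\]
In particular, tame functions are Lipschitz in $x$ with constant $C/t$. By \eqref{derivs},
\[
h^{\rm in}_{xx}=\tfrac a2t^{a-2}e^{\tilde u}(a+D\tilde u),\qquad\Lambda_0=\tfrac{a^2}2t^{a-2}e^{\tilde u}\big|_{\eta=0}.
\]
Next, $DX_t=\eta(\partial_\tau-D)q^{-1/2}$ is $\eta^{a/2}$ times a tame function, and hence so is $Dv^{\rm in}$. It follows that $t\,v^{\rm in}_x$ is tame.

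\paragraph{Bounds for $\eta\ge1$.} Here $d$ is comparable to $y$, and the functions $D^i\ell$ are bounded. The functions $D^iX_t$ with $i\ge1$ decay rapidly in $\eta$. As $X_t=c$ at $y_0$, the functions $X_t$ and $D^iv^{\rm in}$ are bounded for all $y$. Thus $\partial_x^iv^{\rm in}=O(y^{-i})$ for $\eta\ge1$.

\medskip
These bounds give the regularity in (R1) and the estimates in (R2) and (R3) for $S<x\le x_0$. For the Lipschitz continuity of $\Lambda$ in time, note that $\partial_t|_x=\partial_t|_y-X_t\partial_x$. Only a fixed number of derivatives has been used, and the sums in \eqref{ansatz} contribute $O(t^2|\log t|^{C_N})$ to the corresponding norms. So the constants do not depend on $N$, provided that $t\le T_N$ and $T_N$ is small.

\subsection{Extension to the whole interval}
On $(0,1]$ let $h^{\rm out}=\sum_{i=0}^{N+1}t^ih^{(i)}(x)$, with $h^{(0)}=h_0$, be the Taylor polynomial in time determined by \eqref{eq}. It satisfies $h^{\rm out}_t+J[h^{\rm out}]_x=O(t^{N+1})$ on compact subsets of $(0,1]$, and it is constant near $x=1$. On $(0,x_0)$ it is the Taylor polynomial of $h_*(x-ct)$.

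On $I=[x_0/4,x_0/2]$, the difference $h^{\rm in}-h_*(x-ct)$ and its derivatives are smaller than any power of $t$. We join $h^{\rm in}$ and $h^{\rm out}$ by a fixed cut-off function across $I$. The resulting function $\tilde h$ satisfies
\[
\tilde h_t+J[\tilde h]_x=O(t^{N+1})\quad\text{for }x\ge x_0/4,\qquad h^{\rm in}v^{\rm in}-J[\tilde h]=O(t^N)\quad\text{at }x=x_0/4 .
\]
It converges to $h_0$ in $H^1$, since $\tilde h_x$ is bounded and the convergence is smooth away from $x=0$. The two relations above also give $\frac d{dt}\int_\Omega\tilde h=O(t^N)$.

Take $\psi\in C_c^\infty(x_0,1)$ with integral one, and define
\[
\bar h:=\tilde h-\psi\int_\Omega(\tilde h-h_0)\,dx,\qquad\bar v:=-\frac1{\bar h}\int_S^x\bar h_t\,dx'\quad\text{for }x>S .
\]
Then $\bar v(1,t)=0$, and $(\bar h,\bar v)=(h^{\rm in},v^{\rm in})$ for $S<x\le x_0/4$. For $x\ge x_0/4$ we have $\bar h\bar v-J[\bar h]=O(t^N)$, which is (R4). The other bounds hold there with constants independent of $N$, because $\bar h\to h_0$ and $\bar h_t\to h^{(1)}$ smoothly as $t\to0$. Finally, for $0\le x\le S$ we put
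\[
\bar v:=\big(S'+\bar v_x(S+,t)\,d\big)\,\chi(4x/S).
\]
This extension satisfies (R3), and $r=0$ for $x<S$. Proposition \ref{prop:approx} is proved.

\section{Entropy solutions}\label{sec:exact}

\subsection{Uniform estimates}
The next result is the standard existence argument of \cite{BF,BBD,BP}. We include the estimates to account for the potential.

\begin{prop}\label{prop:exist}
For each $R$ there is $T>0$ with the following property. Let $\delta_i\to0$, and let $g_i$ be smooth and constant near $\partial\Omega$, with
\[
\delta_i^{2/5}\le g_i\le\tfrac45,\qquad\|g_i\|_{H^1}\le R,\qquad g_i\to g\text{ in }H^1 .
\]
Then \eqref{eq} with mobility $m_{\delta_i}$ and datum $g_i$ has a classical solution on $[0,T]$ with values in $(0,1]$. A subsequence converges uniformly to an entropy solution with datum $g$.
\end{prop}

\begin{proof}
We drop the index $i$. A classical solution exists locally in time. As long as $0<h\le1$, the energy identity bounds $h$ in $L^\infty(0,T;H^1)$, and it bounds $J/\sqrt{m_\delta(h)}$ in $L^2(\Omega_T)$. As in \cite{BF}, $h$ is then uniformly H\"older continuous, with exponent $\frac12$ in $x$ and $\frac18$ in $t$. In particular $h<1$ up to a time $T=T(R)$.

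For $\beta\in(\frac32,3)$ let $M''(s)=s^{\beta-2}/m_\delta(s)$, with $M(1)=M'(1)=0$. Then $0\le M(s)\le C+C\delta s^{\beta-4}$, so $\int_\Omega M(g_i)\le C$. Put $I_1=\int_\Omega h^{\beta-2}h_{xx}^2$ and $I_2=\int_\Omega h^{\beta-4}h_x^4$. Integration by parts gives $\int_\Omega h^{\beta-3}h_x^2h_{xx}=\frac{3-\beta}3I_2$, and hence $I_2\le9(3-\beta)^{-2}I_1$. Testing the equation with $M'(h)$, we find
\[
\frac d{dt}\int_\Omega M(h)+I_1-\frac{(2-\beta)(3-\beta)}3I_2=-\int_\Omega h^{\beta-2}f(h)h_x^2\le CI_2^{1/2}.
\]
Since $3(2-\beta)/(3-\beta)<1$, this bounds $\int_\Omega M(h)$ in $L^\infty(0,T)$, and $I_1$, $I_2$ in $L^1(0,T)$. For $\beta=2$ we obtain $\delta\int_\Omega h^{-2}\le C$. Together with the H\"older bound, this keeps $h$ away from zero for fixed $\delta$, so the classical solution exists on $[0,T]$.

A subsequence converges uniformly. By parabolic regularity it converges smoothly on compact subsets of the set $P$ of the limit \cite{BF}. On $\{h\le\eps\}$ the fluxes are $O(\eps^{n/2})$ in $L^2$, which gives \eqref{weak}. Lower semicontinuity gives \eqref{energy} and \eqref{entropy}.
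\end{proof}

\subsection{A relative energy estimate}
Let $(S,\bar h,\bar v)$ be as in Proposition \ref{prop:approx}. Let $h$ be an entropy solution on $[t_0,T_N]$ with $h(t_0)=\bar h(t_0)$, where $t_0>0$. With $\phi:=h-\bar h$ we define
\[
\cF:=\frac12\|\phi_x\|^2+\Lambda_0\int_0^Sh\,dx=\frac12\|h_x\|^2+(\Lambda,h)+\frac12\|\bar h_x\|^2 .
\]

\begin{lem}\label{lem:rel}
There is a bounded function $\Gamma\ge0$ such that $\cF(t)\le\int_{t_0}^t\Gamma$ for all $t\in[t_0,T_N]$. At a.e.\ time at which $\cF\le t^{2a-1}$, we have
\begin{align}\label{Gamma}
\Gamma\le\frac Kt\,\cF+KC_N^2t^{2N},\qquad\|\phi\|_{L^\infty}^2\le K\cF .
\end{align}
The constant $K$ depends only on $C_*$, $m$ and $\Psi$. In particular it is independent of $N$ and $t_0$.
\end{lem}

\begin{proof}
\emph{The inequality.} Integrals that contain $h_{xxx}$ are taken over $\{h>0\}$. By \eqref{weak} we have $\frac d{dt}\int_\Omega\Psi(h)=(J,f(h)h_x)$. So \eqref{energy} becomes
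\[
\tfrac12\|h_x(t)\|^2\le\tfrac12\|h_x(t_0)\|^2-\int_{t_0}^t\!\!\int Jh_{xxx} .
\]
We add \eqref{weak} tested with $\Lambda$, and the identity $\frac d{dt}\frac12\|\bar h_x\|^2=-(\bar h_{xx},\bar h_t)$. With $\Xi:=h_{xxx}-\Lambda_x$, this gives
\begin{align}\label{rel1}
\cF(t)\le\int_{t_0}^t\Big[-\int J\,\Xi+(\Lambda_t,h)-(\bar h_{xx},\bar h_t)\Big].
\end{align}
By (R1), $\bar h_{tx}=-\Lambda_0S'+\int_S^x\Lambda_t$ for $x>S$, and $\bar h_{tx}=0$ at $x=1$. Two integrations by parts yield $(\bar h_t,h_{xx})=\int_S^1\Lambda_th-\Lambda_0S'h(S)$. Hence
\begin{align}\label{rel2}
(\Lambda_t,h)-(\bar h_{xx},\bar h_t)=(\bar h_t,\phi_{xx})+\Lambda_0S'h(S)+\Lambda_0'\int_0^Sh .
\end{align}
By the definition of $r$, the flux can be written as
\[
J=m(h)\,\Xi+h\bar v+m(h)\,\mathcal E,\qquad\mathcal E:=r+\bar v\,(G(\bar h)-G(h))+f(\bar h)\bar h_x-f(h)h_x .
\]
Remark \ref{rem}(2) and (R3) give
\begin{align}\label{rel3}
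-\int h\bar v\,\Xi=((h\bar v)_x,h_{xx}-\Lambda)=((h\bar v)_x,\phi_{xx})-\Lambda_0S'h(S).
\end{align}
The terms at the front cancel between \eqref{rel2} and \eqref{rel3}. Moreover $\bar h_t+(h\bar v)_x=(\phi\bar v)_x$, and
\[
((\phi\bar v)_x,\phi_{xx})=-\int_\Omega\big(\tfrac32\bar v_x\phi_x^2+\bar v_{xx}\phi\phi_x\big).
\]
By Young's inequality, the integrand in \eqref{rel1} is at most
\[
\Gamma:=\int_\Omega\Big(m(h)\mathcal E^2+\tfrac32|\bar v_x|\phi_x^2+|\bar v_{xx}\phi\phi_x|\Big)+|\Lambda_0'|\int_0^Sh .
\]

\emph{A pointwise bound.} Assume $0<\cF\le t^{2a-1}$, the case $\cF=0$ being trivial. Define $\varrho\in(0,t]$ by $\cF=t^{2a-4}\varrho^3$. Each point of $[0,S]$ lies in a subinterval of length $\varrho/C_*$. On this subinterval the mean of $h$ is at most $C\cF/(\Lambda_0\varrho)$, and its oscillation is at most $C(\varrho\cF)^{1/2}$. Both are bounded by $Ct^{a-2}\varrho^2=C(\varrho\cF)^{1/2}$. Integrating $\phi_x$ from $S$, we obtain
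\begin{align}\label{pointwise}
\phi^2\le C\cF\,(\varrho+d_+)\qquad\text{in }\Omega .
\end{align}
This is the second bound in \eqref{Gamma}. With (R3) it also gives $\|\bar v_{xx}\phi\|^2\le C\cF/t^2$. So the terms of $\Gamma$ that do not contain $\mathcal E$ are at most $C\cF/t$.

\emph{The term with $\mathcal E$.} The residual $r$ contributes at most $CC_N^2t^{2N}$, and the terms with $f$ contribute at most $C\cF$. Since $n<1$, the function $G(s)$ is a Lipschitz function of $s^{1-n}$. Therefore
\[
m(h)\,(G(h)-G(\bar h))^2\le Ch^n(h^{1-n}-\bar h^{1-n})^2\le\frac{C\phi^2}{\max(h,\bar h)^n}\le C\min\Big(|\phi|^{2-n},\frac{\phi^2}{\bar h^n}\Big).
\]
Recall that $an=3$. For $d\le\varrho$, \eqref{pointwise} gives $|\phi|\le Ct^{a-2}\varrho^2\le Ct^a$, so that $|\phi|^{1-n}\le Ct^{a-3}$. Hence
\[
\int_{\{d\le\varrho\}}|\phi|^{2-n}\le Ct^{a-3}\Big(\frac{\cF}{\Lambda_0}+t^{a-2}\varrho^3\Big)\le\frac{C\cF}t .
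\]
For $d>\varrho$ we use \eqref{pointwise} and (R2):
\[
\int_{\{d>\varrho\}}\frac{\phi^2}{\bar h^n}\le C\cF\int_0^\infty s^{1-2n}(t+s)^{2n-3}\,ds\le\frac{C\cF}t .
\]
The last integral converges because $n<1$. This proves \eqref{Gamma}.
\end{proof}

\subsection{Passing to the limit}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $h_0$ be the datum of Proposition \ref{prop:approx}, and let $T$ be the time from Proposition \ref{prop:exist} for $R=\|h_0\|_{H^1}+2$. Neither depends on $k$. Fix $k$. This determines $C_*$ and then $K$, and we choose $N$ with $2N\ge K+2a$. We shrink $T_N$ so that
\[
T_N\le T,\qquad\|\bar h(t)-h_0\|_{H^1}\le1,\qquad KC_N^2t^{2N+1}<t^{2a-1}\qquad\text{for }0<t\le T_N .
\]

Let $t_i\downarrow0$. By Proposition \ref{prop:exist} there is an entropy solution $h^i$ on $[t_i,t_i+T]$ with $h^i(t_i)=\bar h(t_i)$, obtained as a uniform limit of positive classical solutions. We apply Lemma \ref{lem:rel} to it and put $Y(t)=\int_{t_i}^t\Gamma$, so that $\cF\le Y$. As long as $Y\le t^{2a-1}$, we have
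\[
Y'\le\frac KtY+KC_N^2t^{2N},\qquad Y(t_i)=0,
\]
and therefore
\[
Y(t)\le\frac{KC_N^2}{2N+1-K}\,t^{2N+1}<t^{2a-1}.
\]
Since $Y$ is continuous, this holds on all of $[t_i,T_N]$. By \eqref{Gamma},
\begin{align}\label{close}
\|h^i(t)-\bar h(t)\|_{L^\infty}\le Ct^N\qquad\text{for }t_i\le t\le T_N,
\end{align}
with $C$ independent of $i$. The bound holds for every such $t$ by continuity.

For each $i$ we choose one of the positive classical solutions that approximate $h^i(\cdot+t_i)$. We take it with $\delta_i\le1/i$, within uniform distance $1/i$ of $h^i(\cdot+t_i)$, and with its datum within $H^1$-distance $1/i$ of $\bar h(t_i)$. By (R5) these data converge to $h_0$ in $H^1$. By Proposition \ref{prop:exist}, a subsequence converges uniformly on $\overline{\Omega_T}$ to an entropy solution $h_k$ with datum $h_0$. Passing to the limit in \eqref{close} gives
\[
\|h_k(t)-\bar h(t)\|_{L^\infty}\le Ct^N=o(t^a)\qquad\text{as }t\to0 .
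\]
Together with (R5) this proves \eqref{blowup}. The profiles $F_k$ are pairwise distinct, and so are the solutions $h_k$.
\end{proof}

\end{document}
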